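\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{titlesec}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\alph*),ref=(\alph*)}
\titleformat{\section}{\normalfont\bfseries}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newcommand{\KK}{\mathbf{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qlbar}{\overline{\mathbf{Q}}_{\ell}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfV}{\mathbf{V}}
\newcommand{\bfW}{\mathbf{W}}
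\newcommand{\bfe}{\mathbf{e}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\gspr}{\tilde{\mathfrak{g}}}
\newcommand{\St}{\mathbf{St}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\EV}{\mathcal{E}_{\mathbf{V}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hgr}{\mathcal{H}_n^{\mathrm{gr}}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\hat{\mathcal{T}}}
\newcommand{\JM}{\mathfrak{J}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
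\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{A monoidal functor from the affine\\ to the finite Hecke category in type A}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tolmachov constructed a monoidal functor from equivariant perfect complexes on the Steinberg variety of $\mathrm{GL}_n$ to a proper ideal of the finite monodromic Hecke category. We extend it to a monoidal functor from the whole affine Hecke category onto the whole finite Hecke category. The extension has a graded lift, defined over $\ZZ$, which is uniquely determined by the same two properties as the projection of Hecke algebras that it categorifies. This proves Elias's conjecture on the flattening functor. The main step is to identify the homotopy category of Soergel bimodules with the quotient of a framed affine Hecke category by the ideal generated by a single object.
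\end{abstract}

\tableofcontents

\section{Notations.}

The coefficient ring $\KK$ is a field or $\ZZ$, unless stated otherwise. Fix $n\geq 2$. Let $\bfV=\KK^n$, $\bfG=\mathbf{GL}(\bfV)$ and $\g=\operatorname{Lie}\bfG$. Let $\bfB=\bfT\bfU$ be the group of lower triangular matrices, with Lie algebra $\bb$. Weights of $\bfT$ are written $\lambda=\sum\lambda_i\bfe_i$. Let $Q^+$ be the monoid generated by $\bfe_i-\bfe_j$, $i<j$. It contains the weights of $\cO(\bb)$ and $\cO(\bfU)$, and its elements satisfy $\lambda_1\geq0$. The Weyl group $W=S_n$ has simple reflections $s_i$ and longest element $w_0$.

Put $R=\KK[x_1,\dots,x_n]$ with $\deg x_i=2$, $\Lambda=R^W$ and $A=R\otimes_\Lambda R$. The grading shift is $M(1)_d=M_{d+1}$, and $R_w$ is the bimodule $R$ with right action twisted by $w$. Let $\SBim_n$ be the category of graded Soergel bimodules, that is, summands of sums of shifts of tensor products of the $R\otimes_{R^{s_i}}R$. Let $\Hgr=K^b(\SBim_n)$ be its bounded homotopy category.

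Triangulated categories are regarded as stable $\infty$-categories, and monoidal functors between them are exact and homotopy coherent. In the graded setting they are linear over graded $\KK$-modules. We write $\langle\dots\rangle$ for the thick subcategory generated by the listed objects and their grading shifts, and
\[
\HOM^i(M,N)=\bigoplus_{d\in\ZZ}\Hom(M,N(d)[i]).
\]
The convolution $M\star N$ is abbreviated to $MN$.

We use the universal property of $K^b$ (see \cite{ES}, \cite{LMRSW}): for an idempotent-complete additive category $\cS$, exact functors $K^b(\cS)\to\cC$ are the same as additive functors $\cS\to\cC$, and likewise for monoidal functors. In particular, if $\cS\subset\cC$ is full, closed under grading shifts and has $\HOM^i=0$ for $i\neq0$, then $K^b(\cS)\simeq\langle\cS\rangle$.

\section{Introduction.}

\subsection{Linear structures.} Let $\KK=\Qlbar$, and let $\cH_n$ be the completed unipotently monodromic Hecke category of $\mathrm{GL}_n$ from \cite{BY}. Let $\gspr\to\g$ be the Grothendieck--Springer resolution, $\St=\gspr\times_\g\gspr$ the Steinberg variety, and $\widehat\St$ its base change from $\Lambda=\cO(\g)^\bfG$ to the completion $\hat\Lambda$ at the origin. Bezrukavnikov \cite{B} identified $D^b_{\coh,\bfG}(\widehat\St)$ with the completed monodromic affine Hecke category.

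The main theorem of \cite{T} provides a monoidal functor
\[
\varpi:\perf_\bfG(\St)\to\cH_n .
\]
Its source is a proper ideal of the coherent category, and it takes values in the proper ideal $\cH_n^\perf$ generated by the big tilting object $\T_{w_0}$. It is built from two linear structures on $\cH_n^\perf$ over $\gspr/\bfG$, that is, two actions of $\perf(\gspr/\bfG)$. Whether $\varpi$ extends to the whole affine Hecke category is left open in \cite[Remark 2.2.1]{T}. We show that it does.

Let $\Theta^\lambda$ be the line bundle of weight $\lambda$ on the diagonal $\gspr\subset\St$, and put $\one=\Theta^0$, $\Theta_i=\Theta^{\bfe_i}$. Let $\JM_\lambda$ be the Rouquier complex of the braid $\prod j_i^{\lambda_i}$, where $j_1=1$ and $j_{i+1}=\tilde s_ij_i\tilde s_i$ are the Jucys--Murphy braids.

\begin{theorem}\label{thm:main}
There is a monoidal functor
\[
\hat\flat:D^b_{\coh,\bfG}(\widehat\St)\to\cH_n
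\]
with the following properties.
\begin{enumerate}
\item\label{main:section} It has a fully faithful monoidal section, and $\hat\flat(\Theta^\lambda)\simeq\JM_\lambda$.
\item\label{main:linear} The whole category $\cH_n$ has two commuting linear structures over $\gspr/\bfG$, its monoidal structure is linear over $\g/\bfG$, and $\hat\flat$ respects these structures.
\item\label{main:perf} The composition of $\hat\flat$ with the pullback from $\perf_\bfG(\St)$ is isomorphic to $\varpi$.
\item\label{main:springer} Up to a shift, $\hat\flat(\wedge^k\bfV\otimes\one)$ is the Harish-Chandra transform of the unipotent projection of the Springer sheaf attached to the $k$-th exterior power of the permutation representation of $W$.
\end{enumerate}
\end{theorem}

Part \ref{main:linear} includes a braided functor from $\Rep(\bfG)$ to the Drinfeld center of $\cH_n$, with no perverse truncation of the convolution.

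\subsection{The projection of Hecke algebras.} The projection from the extended affine Hecke algebra of $\mathrm{GL}_n$ to the finite one is the unique homomorphism that is the identity on the finite subalgebra and sends the Bernstein generator $\theta_1$ to $1$. To categorify it one needs graded categories, which are not treated in \cite{T}. Let $\KK$ again be a field or $\ZZ$, and put
\[
\E=D^b_{\coh,\bfG\times\Gm}(\St).
\]
This category contains $\Hgr$ as a full monoidal subcategory (Proposition~\ref{prop:soergel}). The characterization of the projection then holds verbatim for categories.

\begin{theorem}\label{thm:graded}
There is a monoidal functor $\flat:\E\to\Hgr$ whose restriction to $\Hgr$ is monoidally isomorphic to the identity and which satisfies $\flat(\Theta_1)\simeq\one$. It is unique up to monoidal isomorphism.
\end{theorem}

Let $\cD_n^{\mathrm{ext}}$ be the diagrammatic extended affine Hecke category of \cite{MT}, \cite{E}, with rotation object $\rho$. The following was conjectured by Elias \cite[Section 1.6]{E}.

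\begin{corollary}\label{cor:elias}
There is a monoidal functor $K^b(\cD_n^{\mathrm{ext}})\to K^b(\SBim_n)$ that is the standard one on the finite diagrammatic category and sends $\rho$ to the Rouquier complex of $\tilde s_1\cdots\tilde s_{n-1}$. It extends every monoidal functor from $\cD_n^{\mathrm{ext}}$ to the ordinary homotopy category of $\SBim_n$ with these two properties.
\end{corollary}

\subsection{The finite Hecke category as a quotient.} We construct $\flat$ by imposing the relation $\theta_1=1$. There is no non-zero morphism $\one\to\Theta_1$ in $\E$, so we first adjoin one. Put
\[
\EV=D^b_{\coh,\bfG\times\Gm}(\St\times\bfV).
\]
Since $\Theta_1$ is a quotient of $\bfV\otimes\one$, the tautological vector $v\in\bfV$ gives a morphism $\one\to\Theta_1$ in $\EV$. Let $C$ be its cone, and let $\I$ be the thick two-sided ideal generated by $C$.

\begin{theorem}\label{thm:quotient}
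The composition $\Hgr\to\EV\to\EV/\I$ is a monoidal equivalence.
\end{theorem}

The proof has two steps. In the subcategory of $\EV$ generated by the finite braids and $\Theta_1$, without $\Theta_1^{-1}$, an estimate of weights shows that the ideal generated by $C$ is right orthogonal to $\Hgr$. One then recovers $\EV$ by inverting $\det\bfV$, which is already invertible in the quotient.

The quotient has a geometric meaning. The singular support of an object of $\EV$ projects to a set of triples $(x,y,v)\in\g\times\g\times\bfV$. In characteristic zero, passing to $\EV/\I$ is the restriction to the triples in which $v$ is cyclic for the pair $x,y$ (Proposition~\ref{prop:support}). By comparison, $\varpi$ is the restriction to the locus where $v$ is cyclic for $x$ alone.

\begin{remark}
We do not identify the central structure on the objects in Theorem~\ref{thm:main}\ref{main:springer} with the geometric one, and we prove uniqueness only in the graded setting. Nor do we prove the conjecture of \cite{GNR} on the flag Hilbert scheme.
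\end{remark}

\subsection{Related work.} A functor from the \emph{additive} diagrammatic category to the homotopy category of finite Soergel bimodules was announced in \cite{E}. It was constructed, in mirror conventions and for the root span realization, by Mackaay, Miemietz and Vaz \cite{MMV}, who leave its extension to complexes open. The existence of that extension is assumed in \cite{GN}.

The idea of adding a cyclic vector is due to Oblomkov and Rozansky \cite{OR1}, \cite{OR2}, \cite{OR3}. They work with two-periodic matrix factorizations over $\mathbb C$, and realize the projection of braid groups by restriction to a stable locus. In \cite{OR3} they embed an additive subcategory of their stable category fully faithfully into $\SBim_n$, and show that $\wedge^\bullet\bfV$ accounts for the Hochschild degree. Theorem~\ref{thm:quotient} and Proposition~\ref{prop:support} give a graded coherent counterpart of their model, and identify it with the entire monoidal category $K^b(\SBim_n)$. Our proofs do not use their results. The weight estimate is in the spirit of the window theorems of \cite{HL}.

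Tao and Travkin \cite{TT} present the affine Hecke category as a monoidal colimit of finite ones. The functor constructed here was one of their motivations, and they note that they do not know how to construct the higher homotopies it requires. We use a version of their theorem for uniqueness only. Theorem~\ref{thm:main}\ref{main:springer} was predicted in the introduction of \cite{BT}, and we use the results of that paper to prove it.

\section{Coherent affine Hecke category.}

\subsection{Standard objects.} A point of $\gspr$ is an element $x\in\g$ together with an $x$-stable flag $\bfV=F^0\supset\dots\supset F^n=0$. The line bundle $\cL_i=F^{i-1}/F^i$ has weight $\bfe_i$, and $x$ acts on it by $x_i$. The group $\Gm$ acts so that linear functions on $\g$ have degree $2$, and acts trivially on $\bfV$. Points of $\St$ are written $(x,F,F')$.

The scheme $\St$ is a complete intersection, so it is also the derived fiber product. Convolution makes $\E$ and $\EV$ monoidal categories, linear over equivariant perfect complexes on $\g$ and on $\g\times\bfV$, respectively. The pullback along $p:\St\times\bfV\to\St$ is monoidal, and we often omit it from the notation. For a representation $\bfW$ of $\bfG$, the object $Z_\bfW=\bfW\otimes\one$ is central. It has a filtration by the $\Theta^\lambda$, where $\lambda$ runs through the weights of $\bfW$.

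For $1\leq i<n$, let $\St_i\subset\St$ be given by $F^j=F'^j$ for $j\neq i$. It is the union of the diagonal and a second smooth component $\Gamma_i$, which meets the diagonal along $x_i=x_{i+1}$. Put $B_i=\cO_{\St_i}(1)$ and $\nabla_i=\cO_{\Gamma_i}(1)$. There are exact sequences, the first of which defines $\Delta_i$:
\begin{equation}\label{eq:triangles}
0\to\Delta_i\to B_i\to\one(1)\to0,\qquad 0\to\one(-1)\to B_i\to\nabla_i\to0 .
\end{equation}

\begin{proposition}[{\cite[Theorem 1.3.2 and Section 1.5]{BR1}}]\label{prop:braid}~
\begin{enumerate}
\item The objects $\Delta_i$ and $\nabla_i$ are mutually inverse, and the $\nabla_i$ satisfy the braid relations.
\item\label{braid:theta} We have $\Theta_{i+1}\simeq\Delta_i\Theta_i\Delta_i$, and $\Theta_j\Delta_i\simeq\Delta_i\Theta_j$ for $j\neq i,i+1$.
\end{enumerate}
\end{proposition}

In loc.\ cit.\ these are isomorphisms of kernels on $\gspr\times\gspr$ for $\mathrm{SL}_n$ over $\ZZ$. Our kernels are obtained from those by base change along $\g\to\mathfrak{sl}_n^*$. Each relation says that a certain complex with trivial central character is the structure sheaf of the diagonal, so it also holds $\bfG$-equivariantly on $\St$.

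Define $\Delta_w$ and $\nabla_w$ for $w\in W$ by reduced words. By \eqref{eq:triangles}, the composition $\Delta_i\to B_i\to\nabla_i$ has the same cone as $x_i-x_{i+1}:\one(-1)\to\one(1)$, and
\begin{equation}\label{eq:quadratic}
\langle\one,\Delta_i\rangle=\langle\one,B_i\rangle=\langle\one,\nabla_i\rangle .
\end{equation}
It follows that $\E_f=\langle\nabla_w:w\in W\rangle$ is a monoidal subcategory containing all $\Delta_i$ and $B_i$.

\begin{lemma}\label{lem:generation}
The objects $\Theta^\lambda\nabla_w$ generate each of $\E$, $\EV$ and $D^b_{\coh,\bfG}(\widehat\St)$. In particular, all objects of these categories are dualizable.
\end{lemma}

\begin{proof}
Stratify by the relative position of $F$ and $F'$. Up to a grading shift, $\nabla_w$ is the direct image of the structure sheaf of a derived fiber product of schemes $\Gamma_i$. It is supported on the strata $\leq w$. Over the stratum $w$, the classical fiber product maps isomorphically to the stratum and has the expected dimension. So $\nabla_w$ restricts there to the structure sheaf of the stratum.

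By induction on closed unions of strata, it suffices to show that the line bundles attached to characters generate the derived category of each stratum. As a stack, the stratum is the quotient of $\bb\cap{}^w\bb$ (multiplied by $\bfV$, or completed) by $\bfB\cap{}^w\bfB$, and by $\Gm$ in the graded cases. This affine scheme is regular, so equivariant vector bundles generate. The cocharacter $(-1,\dots,-n)$ grades its coordinate ring non-negatively, with $R$ or its completion in degree zero. The lowest degree part of the module of sections of a bundle is free over this subring and is fixed by the unipotent radical. It therefore generates a subbundle that is a sum of line bundles attached to characters. We conclude by induction on the rank.

The last assertion holds because the generators are invertible.
\end{proof}

\subsection{Steinberg cross-section.} The quotient by $\bfG$ of the open subset of $\g\times\bfV$ where $v$ is cyclic for $x$ is $\Spec\Lambda$. Over this subset, a stable flag is the same as a factorization of the characteristic polynomial into linear factors. So the corresponding open substacks of $(\gspr\times\bfV)/\bfG$ and $(\St\times\bfV)/\bfG$ are $\Spec R$ and $\Spec A$. Restriction gives a $t$-exact monoidal functor $\kappa$ from $\EV$, and hence from $\E$, to the derived category of graded $A$-modules with the product $\otimes_R^{\mathrm L}$. We have
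\[
\kappa(B_i)=R\otimes_{R^{s_i}}R(1),\qquad\kappa(\nabla_i)=R_{s_i}(1),\qquad\kappa(Z_\bfV)=R[X]\Big/\prod_i(X-x_i).
\]
A cyclic vector does not lie in $F^1$, so $\kappa(C)=0$ and $\kappa(\Theta_1)=R$.

\subsection{A vanishing statement.} Write $\tau(M)=\HOM^\bullet(\one,M)$. If $P$ is invertible, then
\begin{equation}\label{eq:cyclic}
\tau(PM)\simeq\HOM^\bullet(P^{-1},M)\simeq\tau(MP).
\end{equation}

\begin{proposition}\label{prop:vanishing}
In the category $\E$:
\begin{enumerate}
\item\label{van:unit} $\tau(\one)=R$, in cohomological degree zero;
\item\label{van:main} $\tau(\Theta^\lambda K)=0$ whenever $K\in\E_f$ and $\lambda_1>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W_1=\langle s_2,\dots,s_{n-1}\rangle$. An element of $W$ either lies in $W_1$ or is a length-additive product $as_1b$ with $a,b\in W_1$. By \eqref{eq:cyclic},
\[
\tau(\Theta^\lambda\nabla_a\nabla_1\nabla_b)\simeq\HOM^\bullet(\Delta_1,\nabla_b\Theta^\lambda\nabla_a).
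\]
In view of \eqref{eq:quadratic}, for \ref{van:main} it is enough to prove that $\HOM^\bullet(L,M)=0$ for
\[
L\in\{\one,B_1\},\qquad M=\nabla_b\Theta^\lambda\nabla_a,\qquad a,b\in W_1 .
\]

Fix $F$ to be the standard flag, so that $\St/\bfG=\mathbf Y/\bfB$, where $\mathbf Y$ parametrizes pairs $(x,F')$. Let $\Spec S\subset\mathbf Y$ be the $\bfT$-stable open subset where $F'=uF$ with $u$ upper unitriangular. The ring $S$ is the quotient of $\cO(\bb)[u_{ij}:i<j]$ by the regular sequence $f_{ij}=(u^{-1}xu)_{ij}$, $i<j$. Both $u_{ij}$ and $f_{ij}$ have weight $\bfe_j-\bfe_i$.

The support of $M$ lies in $\{F^1=F'^1\}$. It meets the support of $L$ only in $\{F=F'\}$, which is contained in $\Spec S$. Hence $\Ext^\bullet_{\mathbf Y}(L,M)=\Ext^\bullet_S(L,M)$ as $\bfT$-modules. We estimate the weights coming from $L$ and from $M$ separately.

The module $L$ is the quotient of $\cO(\bb)[u_{ij}]$ by a regular sequence. For $\one$ this is the sequence of all $u_{ij}$, and for $B_1$ one replaces $u_{12}$ by $f_{12}$. By \cite[Theorem 4]{Ta}, $L$ has a free resolution over $S$ with one exterior generator for each member of this sequence and one divided power generator for each $f_{ij}$. Each generator has the weight of the corresponding function. So all basis elements of the resolution other than $1$ have weights in $-Q^+\setminus\{0\}$.

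The complex $M$ is the direct image of a line bundle on a derived scheme of chains of $x$-stable flags, all of which contain the hyperplane $F^1$. The conditions on such a chain involve only $x|_{F^1}$. So this scheme is the product of the space $\mathbb A^n$ of first columns of $x$ and the analogous scheme for $\mathbf{GL}(F^1)$. The subgroup $\operatorname{diag}(t,1,\dots,1)$ acts trivially on the second factor, with non-negative weights on $\cO(\mathbb A^n)$, and with weight $\lambda_1$ on the line bundle. Hence every weight $\mu$ of the cohomology of $M|_{\Spec S}$ has $\mu_1\geq\lambda_1$.

It follows that all weights of $\Ext^\bullet_{\mathbf Y}(L,M)$ have $\mu_1>0$. The cohomology of a $\bfB$-module $E$ is computed by the normalized Hochschild complex, whose terms are $(E\otimes(\cO(\bfU)/\KK)^{\otimes r})^\bfT$. These vanish if all weights of $E$ have $\mu_1>0$. This proves \ref{van:main}.

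For $L=M=\one$, the same resolution shows that $\Ext^\bullet_{\mathbf Y}(\one,\one)$ has weights in $Q^+$, and that its zero weight space is $\cO(\bb)^\bfT=R$ in degree zero. The weights of $\cO(\bfU)/\KK$ lie in $Q^+\setminus\{0\}$, so \ref{van:unit} follows.
\end{proof}

\subsection{Soergel objects.} Put $\rho=\Theta_1\Delta_1\cdots\Delta_{n-1}$, and define $\Delta_0,\nabla_0,B_0$ by conjugating $\Delta_{n-1},\nabla_{n-1},B_{n-1}$ by $\rho$. Then \eqref{eq:triangles}, read as distinguished triangles, and \eqref{eq:quadratic} hold for all $i\in\ZZ/n$.

Proposition~\ref{prop:braid} gives the Bernstein presentation of the extended affine braid group. We use its standard comparison with the Coxeter presentation (see \cite[Section 1.1]{BR1}, \cite[Section 2]{E}). Thus $\rho\nabla_i\rho^{-1}\simeq\nabla_{i+1}$ for $i\in\ZZ/n$, and reduced words define $\Delta_w,\nabla_w$ for all $w$ in the extended affine Weyl group $W^\aff\rtimes\langle\rho\rangle$. For the translation $t_\lambda$ by a weight with $\lambda_1\geq\dots\geq\lambda_n$, we have $\nabla_{t_\lambda}\simeq\Theta^\lambda$.

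\begin{lemma}\label{lem:orthogonal}
Let $v,w\in W^\aff$. As a graded left $R$-module, $\HOM^\bullet(\Delta_v,\nabla_w)$ is $R$ in cohomological degree zero if $v=w$, and is zero otherwise.
\end{lemma}

\begin{proof}
First let $v=e\neq w$. Conjugating by a power of $\rho$, we may assume that $s_0$ occurs in a reduced word for $w$. Then $w\in Wt_\lambda W$ for a non-zero $\lambda$ with $\lambda_1\geq\dots\geq\lambda_n$ and $\sum\lambda_i=0$, so that $\lambda_1>0$. We have $\nabla_w\simeq P\Theta^\lambda P'$ for some finite braids $P,P'$. Hence $\tau(\nabla_w)=0$ by \eqref{eq:cyclic} and Proposition~\ref{prop:vanishing}\ref{van:main}. The case $v=w=e$ is Proposition~\ref{prop:vanishing}\ref{van:unit}.

We continue by induction on the length of $v$. If $vs_i<v$, then
\[
\HOM^\bullet(\Delta_v,\nabla_w)\simeq\HOM^\bullet(\Delta_{vs_i},\nabla_w\nabla_i)\simeq\HOM^\bullet(\Delta_{vs_i},\nabla_{ws_i}).
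\]
The second isomorphism is clear if $ws_i>w$. Otherwise $w\neq vs_i$, and the cone of $\nabla_{ws_i}\simeq\nabla_w\Delta_i\to\nabla_w\nabla_i$ lies in $\langle\nabla_w\rangle$, so it does not contribute.
\end{proof}

\begin{lemma}\label{lem:Bi}
The object $B_i$ is isomorphic to its left and right duals, to $B_i\Delta_i(1)$ and to $\rho B_{i-1}\rho^{-1}$.
\end{lemma}

\begin{proof}
By \eqref{eq:triangles} and Lemma~\ref{lem:orthogonal}, both $\HOM^\bullet(\one,B_i)$ and $\HOM^\bullet(B_i,\one)$ equal $R(-1)$ in degree zero. So the classes of the two triangles \eqref{eq:triangles} are bases of the $\KK$-modules $\Hom(\one(1),\Delta_i[1])$ and $\Hom(\nabla_i,\one(-1)[1])$. Now dualize the second triangle, multiply it by $\Delta_i(1)$, or conjugate the first triangle for $i-1$. This presents each listed object as an extension of $\one(1)$ by $\Delta_i$ whose class is a basis element. Any two such extensions are isomorphic objects.
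\end{proof}

Let $\cS\subset\E$ consist of the summands of sums of shifts of products of the $B_i$, $i\in\ZZ/n$, and $\rho^{\pm1}$. For a proper subset $J\subset\ZZ/n$, define $\cS_J$ in the same way using only the $B_i$ with $i\in J$, and put $\E_J=\langle\cS_J\rangle$.

\begin{proposition}\label{prop:soergel}
On $\cS$ we have $\HOM^i=0$ for $i\neq0$. The functor $\kappa$ is faithful on $\cS$ and fully faithful on each $\cS_J$. Consequently, there is a $\Lambda$-linear monoidal equivalence $\E_f\simeq\Hgr$ taking $\Delta_i$ and $\nabla_i$ to the Rouquier complexes.
\end{proposition}

\begin{proof}
Monoidal functors preserve duals. So, by Lemma~\ref{lem:Bi}, it suffices to consider morphisms from $\one$ to $B\rho^m$, where $B$ is a product of objects $B_i$. The center of $\bfG$ acts on this object with weight $m$, so we may assume $m=0$.

If $s_iw>w$, then $B_i\nabla_w$ is an extension of $\nabla_{s_iw}$ by $\nabla_w(-1)$. Otherwise $B_i\nabla_w\simeq B_i\nabla_{s_iw}(1)$. Hence
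\begin{equation}\label{eq:filtration}
B\nabla_u\text{ is an iterated extension of objects }\nabla_w(d),\quad\text{for every }u\in W^\aff.
\end{equation}
Take $u=e$. Since $\tau(\nabla_w)=0$ for $w\neq e$, the filtration can be reordered to give a triangle $B'\to B\to B''$. Here $B'$ is a sum of grading shifts of $\one$, and $B''$ is an iterated extension of objects $\nabla_w(d)$ with $w\neq e$. Therefore $\tau(B)=\tau(B')=\HOM^0(R,\kappa B')$, in degree zero.

The bimodule $\kappa B'$ is a submodule of $\kappa B$, which gives faithfulness. If $B_0$ does not occur in $B$, then the quotient $\kappa B''$ is filtered by shifts of $R_w$ with $e\neq w\in W$. There are no non-zero maps from $R$ to it, which gives fullness for $J=\{1,\dots,n-1\}$. The general case follows by conjugating by a power of $\rho$. The last assertion is the universal property of $K^b$.
\end{proof}

From now on we identify $\E_f$ with $\Hgr$.

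\section{Construction of the functor.}

\subsection{Polynomial subcategory.} Call an object of $\EV$ a \emph{positive word} if it is a product of copies of $\Theta_1$ and of $\Delta_i^{\pm1}$, $1\leq i<n$. By Proposition~\ref{prop:braid}, every $\Theta_j$ is a positive word. Let $\E^+\subset\EV$ be the thick subcategory generated by positive words. Let $\I^+$ be the thick subcategory generated by the objects $PCP'$ with $P,P'$ positive words. Then $\E^+$ is monoidal, and $\I^+$ is a two-sided ideal in it.

\begin{lemma}\label{lem:polynomial}
The category $\E^+$ is generated by the objects $\Theta^\lambda K$ with $K\in\E_f$ and all $\lambda_i\geq0$.
\end{lemma}

\begin{proof}
We have $\Delta_i\Theta_i\simeq\Theta_{i+1}\nabla_i$ and $\nabla_i\Theta_{i+1}\simeq\Theta_i\Delta_i$, and the other $\Theta_j$ commute with $\Delta_i$. By \eqref{eq:quadratic}, it follows that $\E_f\Theta_j\subset\langle\Theta_l\E_f:1\leq l\leq n\rangle$. This lets us move all factors $\Theta_j$ of a positive word to the left.
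\end{proof}

\begin{proposition}\label{prop:plus}
We have $\HOM^\bullet(K,M)=0$ for all $K\in\E_f$ and $M\in\I^+$. The functor $\E_f\to\E^+/\I^+$ is an equivalence.
\end{proposition}

\begin{proof}
For the first assertion we may assume that $K$ is a finite braid and $M=PCP'$. By \eqref{eq:cyclic},
\[
\HOM^\bullet(K,PCP')\simeq\tau(CP'K^{-1}P),
\]
and $P'K^{-1}P$ is a positive word. By Lemma~\ref{lem:polynomial}, it is enough to show that $\tau(C\Theta^\lambda K')=0$ in $\EV$ for $K'\in\E_f$ and $\lambda_1\geq0$.

The object $C$ is the line bundle $\cL_1$ on the divisor $\{v\in F^1\}$ of the diagonal $\gspr\times\bfV$. So $p_*C$ is the sheaf
\[
\bigoplus_{d\geq0}\cL_1\otimes\operatorname{Sym}^d(F^1)^*
\]
on the diagonal of $\St$. The bundle $F^1$ is filtered by $\cL_2,\dots,\cL_n$. Hence each summand is filtered by objects $\Theta^\mu$ with $\mu_1=1$. By adjunction and the projection formula, $\tau(C\Theta^\lambda K')=\tau((p_*C)\Theta^\lambda K')$, and at most one summand on the right has trivial central character. The vanishing now follows from Proposition~\ref{prop:vanishing}\ref{van:main}, because $(\mu+\lambda)_1>0$.

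The center of $\bfG$ acts trivially on objects of $\E_f$, and its invariants in $\cO(\bfV)$ are the constants. So $p^*$ is fully faithful on $\E_f$. Morphisms out of an object left orthogonal to $\I^+$ do not change in the Verdier quotient. Hence $\E_f\to\E^+/\I^+$ is fully faithful. Its image is thick, since $\E_f$ is idempotent-complete. The image contains all positive words, since $\Theta_1\simeq\one$ in the quotient.
\end{proof}

\subsection{Inverting the determinant.} Let $D=Z_{\det}\simeq\Theta_1\cdots\Theta_n$. This object is central and is a positive word.

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
By Lemma~\ref{lem:generation}, $\EV$ is the increasing union of the subcategories $D^{-m}\E^+$. The union of the $D^{-m}\I^+$ is therefore a thick two-sided ideal, and so it equals $\I$. Verdier quotients commute with filtered colimits, which gives
\[
\EV/\I\simeq\colim\bigl(\E^+/\I^+\xrightarrow{\,D\,}\E^+/\I^+\xrightarrow{\,D\,}\cdots\bigr).
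\]
In the monoidal category $\E^+/\I^+$ the object $D$ is isomorphic to a finite braid, so it is invertible. Thus all transition functors are equivalences, and $\E^+/\I^+\simeq\EV/\I$. Now apply Proposition~\ref{prop:plus}.
\end{proof}

Define $\flat$ to be the monoidal functor $\EV\to\EV/\I\simeq\Hgr$, and use the same symbol for its composition with $p^*$. The following contains the existence statement of Theorem~\ref{thm:graded}.

\begin{corollary}\label{cor:flat}
The functor $\flat$ is the identity on $\E_f$, and $\flat(\Theta^\lambda)\simeq\JM_\lambda$. There is a monoidal isomorphism $\kappa\circ\flat\simeq\kappa$. The monoidal category $\Hgr$ and the functor $\flat$ are linear over $\perf_{\bfG\times\Gm}(\g\times\bfV)$.
\end{corollary}

\begin{proof}
The first assertion holds by construction. The second follows from $\flat(\Theta_1)\simeq\one$ and Proposition~\ref{prop:braid}\ref{braid:theta}. Since $\kappa(C)=0$, the functor $\kappa$ factors through $\EV/\I$, which gives the third. Finally, the base acts by convolution with central objects, so it preserves $\I$ and its action descends to the quotient.
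\end{proof}

\subsection{Singular support.} In this subsection $\KK$ is an algebraically closed field of characteristic zero. The scheme $\St\times\bfV$ is the complete intersection in $\gspr\times\gspr\times\bfV$ given by $x=x'$. So non-equivariant $\Ext$ groups on it carry cohomology operators of degree $2$, indexed by the linear functions of $y\in\g^*\simeq\g$. By \cite{Gu} and properness of $\St\to\g$, each $\Ext^\bullet_{\St\times\bfV}(M,M')$ is a finitely generated module over $\cO(\g\times\g\times\bfV)$.

Let $\operatorname{supp}M$ be the support of $\Ext^\bullet_{\St\times\bfV}(M,M)$. It is the projection of the singular support of \cite{AG}. Call a triple $(x,y,v)$ \emph{cyclic} if $\KK\langle x,y\rangle v=\bfV$.

\begin{proposition}\label{prop:support}
An object $M\in\EV$ lies in $\I$ if and only if $\operatorname{supp}M$ contains no cyclic triple.
\end{proposition}

\begin{proof}
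Put $S_m=(\cO(\g\times\g\times\bfV)\otimes\det^m)^\bfG$. As in the construction of the Hilbert scheme of the plane, the common zeros of the $S_m$ with $m>0$ are exactly the non-cyclic triples. For $M,M'\in\EV$ and $m\gg0$ we have
\begin{equation}\label{eq:serre}
\bigl(\Ext^\bullet_{\St\times\bfV}(M',M)\otimes{\det}^m\bigr)^\bfG=\HOM^\bullet(M',MD^m)\simeq\HOM^\bullet\bigl(\flat M',\flat(MD^m)\bigr).
\end{equation}
Indeed, by duality we may assume $M'=\one$. Then $MD^m\in\E^+$ for $m\gg0$, and Proposition~\ref{prop:plus} applies.

Suppose $M\in\I$. Taking $M'=M$ in \eqref{eq:serre} shows that every $f\in S_m$, $m>0$, has a power that kills the identity of $M$. So $f$ vanishes on $\operatorname{supp}M$.

Conversely, suppose that all such $f$ vanish on $\operatorname{supp}M$. The sum over $m\geq0$ of the left-hand sides of \eqref{eq:serre} is a finitely generated module over the finitely generated algebra $\bigoplus S_m$. Elements of positive degree act on it nilpotently, so it vanishes in large degrees. Taking $M'=\bigoplus_{w\in W}\nabla_w$, we get $\flat(MD^m)=0$ for $m\gg0$. Hence $M\in\I$.
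\end{proof}

\section{Construction of the linear structure.}

In this section $\KK=\Qlbar$, and we prove Theorem~\ref{thm:main}.

\subsection{Completion.} By \cite{BY} and \cite{BR2}, $\cH_n$ is monoidally equivalent to the bounded homotopy category of Soergel bimodules over the completion of $R$. The equivalence sends free-monodromic standard objects to Rouquier complexes, and $\T_{w_0}$ to $\hat A=A\otimes_\Lambda\hat\Lambda$. We use it as the enhancement of $\cH_n$.

For a category $\cC$ linear over graded perfect $\Lambda$-complexes, let $\hat\cC$ be its idempotent-complete base change to $\perf(\hat\Lambda)$. It is generated by the objects of $\cC$, and the morphisms between these are $\HOM^\bullet\otimes_\Lambda\hat\Lambda$. Thus the base change of $\Hgr$ is $\cH_n$. The monoidal functor $\hat\E\to D^b_{\coh,\bfG}(\widehat\St)$ is fully faithful by flat base change, and is essentially surjective by Lemma~\ref{lem:generation}.

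Define $\hat\flat$ as the base change of $\flat:\E\to\Hgr$. Part \ref{main:section} of Theorem~\ref{thm:main} and the linearity over $\g/\bfG$ follow from Corollary~\ref{cor:flat}. The direct image along the diagonal, followed by $\hat\flat$, is a monoidal functor $\perf(\gspr/\bfG)\to\cH_n$. Left and right convolution with its values give two commuting linear structures, and $\hat\flat$ respects them because it is monoidal. This proves part \ref{main:linear}.

\subsection{Restriction to the perfect subcategory.} The functor $\kappa$ identifies the thick ideal $\cH_n^\perf$ with $\perf(\hat A)$. By \cite[Section 5.5]{T}, under this identification $\varpi$ is the restriction to the completed Steinberg cross-section. In other words, $\kappa\circ\varpi\simeq\kappa$. We also have $\kappa\circ\hat\flat\simeq\kappa$, so part \ref{main:perf} of Theorem~\ref{thm:main} reduces to the following.

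\begin{lemma}
The functor $\hat\flat$ sends $\perf_\bfG(\St)$ to $\cH_n^\perf$.
\end{lemma}

\begin{proof}
The line bundles $\Theta^\lambda\cO_\St\Theta^\mu$ generate $\perf_\bfG(\St)$, so it is enough to consider $\cO_\St$. The category $\E$ acts on equivariant complexes on $\gspr$, and $K\star\cO_\St$ is the pullback of $K\cdot\cO_{\gspr}$. The projections $\Gamma_i\to\gspr$ are proper birational maps of smooth varieties, so $\nabla_i\cdot\cO_{\gspr}\simeq\cO_{\gspr}(1)$. Hence $\E_f$ preserves $\langle\cO_{\gspr}\rangle$.

Since $H^\bullet(\bfB,\cO(\bb))=R$, restriction to the cross-section identifies $\langle\cO_{\gspr}\rangle$ with graded perfect $R$-complexes. Under this identification $K\cdot\cO_{\gspr}$ becomes $\kappa(K)$. Take for $K$ the Soergel bimodule $A$, which is free over $R$. We find that $\cO_\St$ is a direct summand of $A\star\cO_\St$. So $\hat\flat(\cO_\St)$ is a summand of $\T_{w_0}\star\hat\flat(\cO_\St)\in\cH_n^\perf$.
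\end{proof}

\subsection{Exterior powers.} Put $\V_k=\flat(Z_{\wedge^k\bfV})$ and $\HH^k(B)=\Ext^k_{R\otimes R}(R,B)$. The following is the counterpart, in the category of complexes of Soergel bimodules, of a theorem of \cite{OR3} on matrix factorizations.

\begin{theorem}\label{thm:HH}
For $B\in\SBim_n$ we have $\HOM^i(\V_k,B)=0$ for $i\neq0$, and there is a natural isomorphism
\[
\HOM^0(\V_k,B)\simeq\HH^k(B)(-2k).
\]
\end{theorem}

By the universal property of $K^b$, it follows that $\V_k$ corepresents the termwise application of $\HH^k(-)(-2k)$ to complexes, and hence the $k$-th row of Khovanov--Rozansky homology. The main result of \cite{BT} (see Sections 1.2--1.4 there) says that, up to shifts, the object corepresenting this functor is sent in $\cH_n$ to the Harish-Chandra transform described in Theorem~\ref{thm:main}\ref{main:springer}. So that statement follows from Theorem~\ref{thm:HH} by the Yoneda lemma.

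\begin{proof}
Let $N=\kappa(Z_\bfV)=R[X]/\prod(X-x_i)$, and let $N^*$ be its dual over $R$. Let $E\subset N^*$ be the free submodule spanned by the evaluations $\ev_i:X\mapsto x_i$. Put
\[
M(B)=\HOM^0(\V_k,B),\qquad\Phi(B)=\wedge^kN^*\otimes_R\HH^0(B).
\]
Since $\kappa(\V_k)=\wedge^kN$, the functor $\kappa$ gives a natural map $M(B)\to\Phi(B)$. We will realize both sides of the theorem as lattices in $\Phi(B)\otimes_R\operatorname{Frac}R$, and compare them in codimension one.

\emph{Step 1: $M(B)$ is a free submodule of $\Phi(B)$.} The object $\V_k$ is filtered by the $\binom nk$ objects $\JM_\lambda$ with $\lambda\in W(\bfe_1+\dots+\bfe_k)$. Each has the form $\Delta_u\Delta_{u^{-1}}$ with $u\in W$. Indeed, $j_1\cdots j_k$ is the full twist on $k$ strands, and $\JM_{s_i\lambda}\simeq\Delta_i\JM_\lambda\Delta_i$ if $\lambda_i=1$ and $\lambda_{i+1}=0$. So one can take for $u$ the longest permutation sending $\bfe_1+\dots+\bfe_k$ to $\lambda$. Then
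\[
\HOM^\bullet(\JM_\lambda,B)\simeq\HOM^\bullet(\Delta_u,B\nabla_u).
\]
By \eqref{eq:filtration} and Lemma~\ref{lem:orthogonal}, this is a free $R$-module in degree zero. So the same is true of $\HOM^\bullet(\V_k,B)$.

The maps $\Delta_i\to\nabla_i$ become isomorphisms over $\operatorname{Frac}\Lambda$, so that $\JM_\lambda$ becomes isomorphic to $\one$. By Proposition~\ref{prop:soergel}, the map $M(B)\to\Phi(B)$ is then generically bijective. Hence it is injective.

\emph{Step 2: $M(A)=\Phi(A)$ and $M(R)=\wedge^kE$.} The object $\JM_\lambda^{-1}A$ is a grading shift of $A$. So $\kappa$ is bijective on $\HOM^0(\JM_\lambda,A)$. The filtration of $\wedge^kN$ splits over $R$, and the first equality follows.

For the second, apply $\flat$ to the map
\[
Z_\bfV\simeq\Delta_wZ_\bfV\Delta_w^{-1}\to\Delta_w\Theta_1\Delta_w^{-1}.
\]
We obtain a morphism $\V_1\to\one$ whose image under $\kappa$ is a non-zero scalar multiple of $\ev_{w(1)}$. Convolving $k$ such morphisms and restricting along $\wedge^k\bfV\to\bfV^{\otimes k}$ gives $\wedge^kE\subset M(R)$. Both modules are free on $\binom nk$ generators of degree zero, the latter by Step 1. So they are equal.

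\emph{Step 3: the same holds for $\HH^k$.} The $R$-module $\HH^k(B)$ is free by \cite[Corollary 3.6]{GHMN}. The product $\HH^k(R)\otimes_R\HH^0(B)\to\HH^k(B)$ is generically bijective, since $B$ is a sum of copies of $R$ at the generic point of the diagonal. We have $\HH^k(R)=\wedge^k\Der(R)$.

Put $p_m=\frac1m\sum_ix_i^m$. Identify $\Der(\Lambda,R)(-2)$ with $N^*$, so that $\partial/\partial p_1,\dots,\partial/\partial p_n$ is the basis dual to $1,X,\dots,X^{n-1}$. The restriction of $\partial/\partial x_i$ to $\Lambda$ is then $\ev_i$. This makes $M'(B)=\HH^k(B)(-2k)$ a subfunctor of $\Phi(B)\otimes_R\operatorname{Frac}R$, with $M'(R)=\wedge^kE$.

Up to a grading shift, $A\simeq\Hom_\Lambda(R,R)$ is coinduced from the $\Lambda\otimes R$-module $R$. So $\HH^\bullet(A)\simeq\Ext^\bullet_{\Lambda\otimes R}(R,R)=\wedge^\bullet\Der(\Lambda,R)$. The map $\HH^\bullet(R)\to\HH^\bullet(A)$ given by the generator of $\HH^0(A)$ is induced by restriction of derivations. This means that $M'(A)=\Phi(A)$.

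\emph{Step 4: $M=M'$.} As both modules are free, it suffices to compare $M(B)$ and $M'(B)$ at a height one prime $\mathfrak p\subset R$. Let $\mathfrak P$ be its preimage under the multiplication map $A\to R$. Both functors are $A$-linear. So their localizations at $\mathfrak p$ are functorial for all maps $B_{\mathfrak P}\to B'_{\mathfrak P}$ of $A_{\mathfrak P}$-modules.

If $\mathfrak p$ is not generated by a root, then $A_{\mathfrak P}=R_{\mathfrak p}$ and $B_{\mathfrak P}$ is free. If $\mathfrak p$ is generated by a root $\alpha$ with reflection $t$, then $A_{\mathfrak P}\simeq R_{\mathfrak p}[z]/(z^2-\alpha z)$ is a node. The torsion-free module $B_{\mathfrak P}$ is then a sum of localizations of $A$, $R$ and $R_t$. The summands $R_t$ contribute nothing, because $\HH^0(R_t)=0$. On the other summands the two functors agree by Steps 2 and 3.
\end{proof}

\section{Diagrammatic version and uniqueness.}

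In this section $\KK$ is again a field or $\ZZ$.

\subsection{Flattening functor.} We take $\cD_n^{\mathrm{ext}}$ for the realization $R$, with roots $x_i-x_{i+1}$, $i\in\ZZ/n$. The version with a loop rotation parameter maps to this one by setting the parameter to zero. The generating morphisms are polynomials, one-color vertices, two-color vertices (for $n\geq3$), the cups and caps of $\rho$, and the mixed crossings $\rho B_i\rho^{-1}\simeq B_{i+1}$.

\begin{proof}[Proof of Corollary \ref{cor:elias}]
Consider the standard functor from $\cD_n^{\mathrm{ext}}$ to graded $R$-bimodules. After a grading shift of the image of $\rho$, it sends each word in $B_i,\rho^{\pm1}$ to the image under $\kappa$ of the same word in $\cS$. Each generating morphism either is a cup or cap of $\rho$, or can be viewed as a morphism in a single $\cS_J$. By Proposition~\ref{prop:soergel}, its image lifts to $\cS$, and the lifts satisfy all relations because $\kappa$ is faithful on $\cS$. We get a monoidal functor of ordinary categories $\cD_n^{\mathrm{ext}}\to\cS$.

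Since $\cS$ has no negative $\HOM$ groups, it is a full monoidal subcategory of the $\infty$-category $\E$. So this functor extends to $K^b(\cD_n^{\mathrm{ext}})\to\E$. Its composition with $\flat$ has the two required properties.

Now let $F$ be any monoidal functor from $\cD_n^{\mathrm{ext}}$ to the ordinary homotopy category with these properties. Every vertex is obtained from one that avoids the color $0$ by conjugating by a power of $\rho$ and composing with mixed crossings. So $F$ is determined, up to isomorphism, by the images of the mixed crossings. The image of a mixed crossing is an isomorphism between two conjugates of $B_1$, and so is unique up to a scalar. The scalar is fixed by compatibility with the dots $B_i\to\one(1)$. Hence $F$ is isomorphic to the restriction of our functor.
\end{proof}

\subsection{Colimit presentation.} Let $\Cat$ be the symmetric monoidal $\infty$-category of small idempotent-complete stable categories linear over graded perfect $\KK$-complexes. Decomposing by central characters and using Lemma~\ref{lem:generation}, we get
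\[
\E=\bigoplus_{m\in\ZZ}\E^0\rho^m,\qquad\E^0=\langle\Delta_w:w\in W^\aff\rangle .
\]
Let $\Pi$ be the poset of proper subsets of $\ZZ/n$. It has a least element, so it is weakly contractible. The following is proved in \cite{TT} for $D$-modules. We give a proof in our setting.

\begin{proposition}\label{prop:colimit}
The category $\E^0$ is the colimit of the $\E_J$, $J\in\Pi$, in algebras in $\Cat$.
\end{proposition}

\begin{proof}
Let $\cA$ be the colimit, and put $\N_J=\E^0\otimes_{\E_J}\cA$. Since $\Pi$ is weakly contractible, modules over $\cA$ are the same as compatible systems of modules over the $\E_J$ \cite[Theorem 4.8.5.11 and Corollary 4.8.5.13]{L}. It follows that $\colim\N_J\simeq\E^0\otimes_\cA\cA=\E^0$.

Pass to ind-completions. The right adjoint $r_J$ of the inclusion of $\E_J$ into $\E^0$ is $\E_J$-linear, because the objects of $\E_J$ are dualizable. So the functor $a\mapsto\one\otimes a$ from $\cA$ to $\N_J$ has right adjoint $r_J\otimes\mathrm{id}$, and is fully faithful. If $vW_J\neq wW_J$, then $r_J(\Delta_v^{-1}\nabla_w)=0$ by Lemma~\ref{lem:orthogonal}. Hence
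\begin{equation}\label{eq:cosets}
\HOM^\bullet_{\N_J}(\Delta_v\otimes a,\nabla_w\otimes a')=0\qquad\text{if }vW_J\neq wW_J .
\end{equation}

List the elements $v_0=e,v_1,\dots$ of $W^\aff$ in order of non-decreasing length. Let $\N_J^m$ be generated by the $\Delta_{v_i}\otimes a$ with $i\leq m$. The fiber $K_w$ of $\Delta_w\to\nabla_w$ lies in the subcategory generated by the $\Delta_v$ with $v$ shorter than $w$. So $\N^m_J$ is also generated by the $\nabla_{v_i}\otimes a$ with $i\leq m$. We have $\N_J=\bigcup_m\N_J^m$ and $\colim\N_J^0=\cA$. It remains to show that $\colim\N_J^{m-1}\to\colim\N_J^m$ is an equivalence for $m>0$.

Put $w=v_m$ and $I=\{i:ws_i<w\}$. This set is non-empty and belongs to $\Pi$. If $J\cap I$ contains an element $i$, then $\Delta_w\otimes a\simeq\Delta_{ws_i}\otimes\Delta_ia$, so that $\N_J^m=\N_J^{m-1}$. If $J\cap I=\varnothing$, we claim that
\begin{equation}\label{eq:pushout}
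\N_J^m\simeq\N_J^{m-1}\sqcup_{\N_\varnothing^{m-1}}\N_\varnothing^m .
\end{equation}
In this case $w$ is the shortest element of $wW_J$. By \eqref{eq:cosets}, the objects $\Delta_w\otimes a$ are left orthogonal to $\N_J^{m-1}$, and the objects $\nabla_w\otimes a$ are right orthogonal to it. Let $\phi_J:\cA\to\N_J^{m-1}$ be the functor $K_w\otimes-$, and let $\phi_J^R$ be the right adjoint of its ind-extension. The right adjoints of the inclusion of $\N_J^{m-1}$ and of $\Delta_w\otimes-$ give a continuous functor
\[
\Ind\N_J^m\to\bigl\{(x,\,a,\,a\to\phi_J^Rx):x\in\Ind\N_J^{m-1},\ a\in\Ind\cA\bigr\}.
\]
By the two orthogonality properties, it sends $x\in\N_J^{m-1}$ to $(x,0,0)$, and $\Delta_w\otimes a$ to $(\phi_Ja,a,\mathrm{unit})$. These two objects corepresent $\Hom(x,-)$ on the first component and $\Hom(a,-)$ on the second. So the functor is fully faithful on compact generators and sends them to compact generators. It is therefore an equivalence. Since $\phi_J$ factors through $\phi_\varnothing$, this description shows that the square of right adjoints corresponding to \eqref{eq:pushout} is Cartesian. This proves the claim.

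Let $\mathcal X=\colim\N_J^{m-1}$ and $\mathcal Z_J=\mathcal X\sqcup_{\N_J^{m-1}}\N_J^m$, so that $\colim\mathcal Z_J=\colim\N_J^m$. The two cases above show that $\mathcal Z_{J\cap I}\to\mathcal Z_J$ is an equivalence for every $J$. The map $J\mapsto J\cap I$ from $\Pi$ to the poset of subsets of $I$ is a right adjoint, and so is cofinal. Hence $\colim\mathcal Z_J=\mathcal Z_I=\mathcal X$.
\end{proof}

\begin{lemma}\label{lem:crossed}
For an algebra $\cC$ in $\Cat$, monoidal functors $\E\to\cC$ are the same as triples consisting of a monoidal functor $F:\E^0\to\cC$, an invertible object $L\in\cC$, and a monoidal isomorphism $F\circ\Ad_\rho\simeq\Ad_L\circ F$.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.8.5.11]{L}, maps of algebras are the same as pointed linear functors between their module categories. So a triple is the same as a pointed functor to $\Mod\cC$ from the coequalizer of the identity and $\Ad_\rho$ on $\Mod\E^0$. Passing to right adjoints, this coequalizer is the category of $\E^0$-modules $\mathcal M$ with an equivalence $\mathcal M\simeq\Ad_\rho^*\mathcal M$. Both this category and $\Mod\E$ are monadic over $\Mod\E^0$. The free objects on $\mathcal M$ are $\bigoplus_m(\Ad_\rho^*)^m\mathcal M$ and $\bigoplus_m\mathcal M\otimes_{\E^0}\E^0\rho^m$, and the comparison map identifies their summands. So the two categories are equivalent by \cite[Corollary 4.7.3.16]{L}.
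\end{proof}

\subsection{Uniqueness.} We can now complete the proof of Theorem~\ref{thm:graded}. Let $\flat'$ be another functor with the two stated properties. Then $\flat'(\rho)\simeq\Delta_1\cdots\Delta_{n-1}\simeq\flat(\rho)$. Every $\E_J$ is conjugate, by a power of $\rho$, to a subcategory of $\E_f$. So the restrictions of $\flat$ and $\flat'$ to $\E_J$ are fully faithful and monoidally isomorphic.

Let $X_J$ be the connected component containing these restrictions in the space of monoidal functors $\E_J\to\Hgr$. Since $\E_J=K^b(\cS_J)$, the loop space of $X_J$ is the discrete group of monoidal automorphisms of the identity of $\cS_J$. Such an automorphism acts on each $B_i$ by a scalar, and this scalar is $1$ by naturality with respect to $B_i\to\one(1)$. So $X_J$ is contractible.

By Proposition~\ref{prop:colimit}, $X=\lim X_J$ is a contractible component of the space of monoidal functors $\E^0\to\Hgr$. It contains the restrictions of both $\flat$ and $\flat'$. Consider the two triples of Lemma~\ref{lem:crossed} that describe these functors. Their first entries lie in $X$, and their second entries are isomorphic. The third entry is a path in $X$ from $F$ to $\Ad_L^{-1}\circ F\circ\Ad_\rho$, and the space of such paths is contractible. Hence $\flat'\simeq\flat$. \qed

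\end{document}
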